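\documentclass[11pt,a4paper,oneside,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb}

\newcommand{\mR}{\mathbb{R}}
\newcommand{\mC}{\mathbb{C}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\abs}[1]{\lvert #1 \rvert}
\newcommand{\norm}[1]{\lVert #1 \rVert}
\newcommand{\br}[1]{\langle #1 \rangle}
\newcommand{\eps}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\Mi}{M^{\mathrm{int}}}
\newcommand{\hM}{\widehat{M}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem*{definition}{Definition}
\numberwithin{equation}{section}

\title[Limit measures and ray transforms]{Limit measures and ray transforms in transversally anisotropic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

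\begin{abstract}
In their work on the Calder\'on problem in transversally anisotropic geometries, Dos Santos Ferreira, Kurylev, Lassas and Salo asked when a function on the transversal manifold is determined by its integrals against limit measures of quasimodes with frequency $\tau+i\lambda$. Our first result gives a necessary and sufficient condition for every $\lambda \neq 0$, in terms of the attenuated geodesic ray transform. The second shows that on any compact manifold with boundary of dimension at least three, the answer is positive for a generic metric and all $\lambda$. Trapping, conjugate points and nonconvex boundaries are allowed. In fact, for a generic metric, the transform on an arbitrarily small open set of geodesics determines the function along these geodesics. Explicit examples show that genericity cannot be dropped, and that $\lambda \neq 0$ may succeed where $\lambda = 0$ fails. The first result is proved with semiclassical measures. The second combines a Baire category argument with rapidly oscillating conformal perturbations.
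\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction} \label{sec_intro}

The Calder\'on problem asks for the coefficients of an elliptic equation, given the Cauchy data of its solutions. The classical tool is the method of complex geometrical optics. On Riemannian manifolds it applies to conformally transversally anisotropic (CTA) geometries \cite{DKSU}, \cite{DKLS}, where it leads to a problem about quasimodes on a transversal manifold. This paper studies when that problem can be solved.

Throughout, $(M,g)$ denotes the transversal manifold. It is compact, connected and oriented, of dimension $m \geq 2$, with nonempty smooth boundary. A CTA manifold is a compact domain in $\mR \times M$ with a metric $c(dx_1^2 + g)$, where $c>0$.

\begin{definition}
For $\lambda \in \mR$, let $\cM_\lambda$ consist of the weak limits on $M$ of sequences $\abs{v_j}^2\,dV$, where $v_j \in C^2(M)$ and, for some $\tau_j \to \infty$,
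\[
\norm{(-\Delta_g - (\tau_j+i\lambda)^2)v_j}_{L^2(M)} = o(\tau_j), \qquad \norm{v_j}_{L^2(M)} = O(1).
\]
Let $\cM_\lambda^\perp$ be the space of $f \in C(M)$ with $\int f\,d\mu = 0$ for all $\mu \in \cM_\lambda$. We call $\cM_\lambda$ \emph{total} if $\cM_\lambda^\perp = \{0\}$.
\end{definition}

Suppose that two continuous potentials $q_1,q_2$ on a CTA manifold have the same Cauchy data. By \cite[Theorem 1.3]{DKLS}, the Fourier transform of $c(q_1-q_2)$ in $x_1$, taken at frequency $2\lambda$, then belongs to $\cM_\lambda^\perp$. Question 1.1 of \cite{DKLS} asks for which $(M,g)$ the set $\cM_\lambda$ is dense among all bounded measures. Since its elements are positive, we read this as weak density of the linear span, which is the same as totality. The authors of \cite{DKLS} also ask whether quasimodes other than Gaussian beams give further information, and they suggest that $\lambda \neq 0$ might be more favourable than $\lambda = 0$.

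A unit speed geodesic $\gamma:[0,L] \to M$ is \emph{nontangential} if it meets $\partial M$ exactly at its endpoints, transversally at both. We identify these geodesics with their initial vectors. They form an open subset $\Gamma = \Gamma_g$ of the set $\partial_+SM$ of strictly inward unit vectors on $\partial M$. For $a \in \mC$ the attenuated ray transform is
\[
I_a f(\gamma) = \int_0^L e^{-at} f(\gamma(t))\,dt, \qquad \gamma \in \Gamma.
\]
A \emph{trapped measure} is a probability measure on $S\Mi$ which is carried by the geodesics staying in $\Mi$ for all times and is invariant under the geodesic flow. Our first result identifies $\cM_\lambda^\perp$.

\begin{thm} \label{thm_criterion}
Let $f \in C(M)$.
\begin{enumerate}
\item[(a)] If $\lambda \neq 0$, then $f \in \cM_\lambda^\perp$ if and only if $f|_{\partial M} = 0$ and $I_{2\lambda}f = 0$.
\item[(b)] If $f \in \cM_0^\perp$, then $f|_{\partial M} = 0$, $I_0 f = 0$, and $f$ has mean zero for every trapped measure. The converse holds provided that no geodesic which stays in $M$ for all $t \in \mR$ touches $\partial M$.
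\end{enumerate}
\end{thm}

Thus for $\lambda \neq 0$, no choice of quasimodes gives more than Gaussian beams and boundary values do. The proviso in (b) holds, for instance, when $\partial M$ is strictly convex.

It remains to decide when $I_a$ is injective. Let $\cG$ be either the space of all smooth metrics on $M$ or one conformal class of such metrics, with the $C^\infty$ topology. A property holds for a \emph{generic} metric if it holds on a countable intersection of open dense subsets of $\cG$. The next theorem is the main result of the paper.

\begin{thm} \label{thm_generic}
Let $m \geq 3$. A generic metric $g \in \cG$ has the following property. If $a \in \mC$, if $\cO \subset \Gamma$ is open, and if $f \in C(M)$ satisfies $I_a f = 0$ on $\cO$, then $f$ vanishes on every geodesic in $\cO$.

In particular, for a generic metric $I_a$ is injective on $C(M)$ for all $a \in \mC$, and $\cM_\lambda$ is total for all $\lambda \in \mR$.
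\end{thm}

The ray transform hypothesis in \cite[Theorems 1.1 and 1.2]{DKLS} is therefore satisfied generically on every transversal manifold of dimension at least three. The local statement is false for the Euclidean unit ball. A function of $x_1$ with mean zero, supported in $\abs{x_1} < 1/2$, integrates to zero over all lines near the $x_1$ axis.

For comparison, injectivity of $I_0$ is known in the following situations, among others.
\begin{enumerate}
\item[(a)] The manifold is simple (see \cite{Sh}), or $m \geq 3$ and there is a strictly convex foliation \cite{UV}.
\item[(b)] The boundary is strictly convex, there are no conjugate points, and the trapped set is hyperbolic \cite{Gu}.
\item[(c)] The metric is analytic or generic, and every covector is conormal to a measured geodesic without conjugate points \cite{SU}, \cite{FSU}.
\end{enumerate}
The results in (c) are the closest to Theorem \ref{thm_generic}. Their hypothesis makes the problem elliptic, and they also give stability and an open set of metrics. In our setting most covectors may be conormal to no measured geodesic, and we claim neither stability nor openness.

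On surfaces the method gives a smaller result, in which the attenuation is used in an essential way.

\begin{thm} \label{thm_surface}
Let $m = 2$. For a generic $g \in \cG$, the first assertion of Theorem \ref{thm_generic} holds whenever $a \neq 0$, the geodesics in $\cO$ have no conjugate points, and $\cO$ is invariant under reversal of orientation.
\end{thm}

For example, take any rotationally symmetric annulus, with any number of trapping bulges. For all nearby metrics the geodesics normal to one boundary circle cover $M$ and have no conjugate points. So $\cM_\lambda$ is total for all $\lambda \neq 0$ for a generic nearby metric.

The last theorem confirms that $\lambda \neq 0$ can help, and shows that it does not always suffice.

\begin{thm} \label{thm_examples}
Let $m \geq 2$ and $0<c<1$, and give $S^m \subset \mR^{m+1}$ the round metric.
\begin{enumerate}
\item[(a)] If $M = \{x \in S^m \,;\, \abs{x_{m+1}} \leq c\}$, then $\cM_\lambda$ is total if and only if $\lambda \neq 0$.
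\item[(b)] If $M = \{x \in S^m \,;\, x_{m+1} \geq -c\}$, then $\cM_\lambda^\perp$ is infinite dimensional for every $\lambda \in \mR$.
\end{enumerate}
\end{thm}

A related effect of attenuation on the recovery of singularities at conjugate points was found in \cite{MSU}.

These theorems do not give a new uniqueness result for the Calder\'on problem itself. Uniqueness for smooth metrics was recently proved in \cite{OAI}, and for potentials on arbitrary smooth manifolds in \cite{CFKU}, by continuation of Green kernels. Those arguments do not decide whether the limit measures are total or the ray transforms are injective. We also leave open the converse in Theorem \ref{thm_criterion}(b) without the proviso, and generic totality on general surfaces.

The proof of Theorem \ref{thm_generic} has four steps.
\begin{enumerate}
\item For a generic metric, every element of the kernel survives, up to a small error, all small changes of the metric. This is Fort's semicontinuity argument \cite{Fo}.
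\item The data are redundant, as in John's range conditions \cite{Jo}. We use this to construct oscillatory functions on $\cO$ whose backprojection is negligible.
\item We perturb the metric by a tiny conformal factor oscillating in resonance with such a function. The backprojection acquires a nonoscillating part, which must be orthogonal to the kernel.
\item This forces the solution of the transport equation to be affine in the velocity, and then to vanish.
\end{enumerate}
High frequency variations of the metric were used earlier, in a different way, by Ceki\'c and Lefeuvre \cite{CL} to prove generic injectivity on tensors for hyperbolic flows.

Section \ref{sec_measures} proves Theorem \ref{thm_criterion}. Section \ref{sec_generic} contains the category arguments, and Section \ref{sec_microlocal} the oscillatory construction. Theorems \ref{thm_generic} and \ref{thm_surface} are proved in Section \ref{sec_injectivity}, and Theorem \ref{thm_examples} in Section \ref{sec_examples}.

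\section{Limit measures} \label{sec_measures}

Embed $(M,g)$ in a closed connected manifold $(\hM,g)$ of the same dimension. We write $\phi_t$ for the geodesic flow, $X$ for its generator, $\pi: S\hM \to \hM$ for the projection, and $\gamma_z(t) = \pi\phi_t(z)$. Functions on $M$ are extended by zero to $\hM$, and are also regarded as functions on $S\hM$. Complex conjugation gives $\cM_\lambda = \cM_{-\lambda}$, and reversal of geodesics shows that $I_a$ and $I_{-a}$ have the same kernel. So we assume $\lambda \geq 0$ in this section.

We use two results of \cite{DKLS}. First, by Theorem 1.4 there, the measure $f \mapsto I_{2\lambda}f(\gamma)$ belongs to $\cM_\lambda$ for each $\gamma \in \Gamma$. Second, by Section 4.2 there, every semiclassical measure $\nu$ of a sequence $(v_j)$ as in the definition of $\cM_\lambda$ is a finite positive measure on $S\Mi$ satisfying
\begin{equation} \label{transport_measure}
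\int (XF - 2\lambda F)\,d\nu = 0, \qquad F \in C_c^\infty(S\Mi).
\end{equation}
Interior elliptic estimates bound $\tau_j^{-1}\nabla v_j$ in $L^2_{\mathrm{loc}}(\Mi)$, so no interior mass escapes to infinite frequency. Hence each $\mu \in \cM_\lambda$ agrees in $\Mi$ with $\pi_*\nu$ for some such $\nu$.

\begin{lemma} \label{lemma_ae}
For almost every $z \in S(\hM \setminus M)$, the part of $\gamma_z$ lying in $M$ is a locally finite union of nontangential geodesics. The union of all nontangential geodesics is dense in $M$.
\end{lemma}
\begin{proof}
The orbits that are somewhere tangent to $\partial M$ form a smooth image of $S(\partial M) \times \mR$. This has dimension $2m-2$, so the image is a null set. By Poincar\'e recurrence, almost every orbit starting outside $M$ is outside $M$ at arbitrarily large positive and negative times. This proves the first claim. For the second, join a point outside $M$ to a given point of $\Mi$ by a geodesic, and perturb its initial vector.
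\end{proof}

For $z \in S\Mi$, let $T(z)$ be the largest open interval containing $0$ on which $\gamma_z$ stays in $\Mi$, and put $Z(z) = \int_{T(z)} e^{-2\lambda t}\,dt$.

\begin{lemma} \label{lemma_decomposition}
Let $f \in C(M)$ vanish on $\partial M$, and suppose that
\begin{equation} \label{segments}
\int_{T(z)} e^{-2\lambda t} f(\gamma_z(t))\,dt = 0 \quad \text{whenever } Z(z) < \infty.
\end{equation}
If $\lambda = 0$, suppose also that $f$ has mean zero for every trapped measure. Then $f \in \cM_\lambda^\perp$.
\end{lemma}
\begin{proof}
We must show that $\int f\,d\nu = 0$ for every finite positive $\nu$ satisfying \eqref{transport_measure}. For $t \in \mR$ and Borel functions $F \geq 0$ we have
\begin{equation} \label{quasi_invariance}
e^{-2\lambda t}\int_{\{z \,;\, t \in T(z)\}} F \circ \phi_t\,d\nu = \int_{\{z \,;\, -t \in T(z)\}} F\,d\nu.
\end{equation}
It is enough to check this for smooth $F$ compactly supported in the open set on the right. In that case $F \circ \phi_s \in C_c^\infty(S\Mi)$ for $s$ between $0$ and $t$, and $e^{-2\lambda s}\int F \circ \phi_s\,d\nu$ is constant by \eqref{transport_measure}.

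Let $A = \{Z < \infty\}$. On $A$ we have $Z(\phi_t z) = e^{2\lambda t}Z(z)$ for $t \in T(z)$. Apply \eqref{quasi_invariance} to $F = 1_A f/Z$, multiply by $e^{2\lambda t}$, and integrate in $t$. The same computation with $\abs{f}$ justifies Fubini's theorem. We obtain
\[
\int_A f\,d\nu = \int_A \frac{1}{Z(z)}\int_{T(z)} e^{-2\lambda t} f(\gamma_z(t))\,dt\,d\nu(z) = 0.
\]

Let $B$ be the set where $T(z)$ is unbounded below. For $t>0$, \eqref{quasi_invariance} gives
\[
\nu(B) = e^{-2\lambda t}\,\nu(B \cap \{t \in T(z)\}).
\]
If $\lambda > 0$, then $\nu(B) = 0$, and $B$ is the complement of $A$. If $\lambda = 0$, then $T(z) = \mR$ almost everywhere on $B$, and by symmetry almost everywhere outside $A$. The restriction of $\nu$ to $\{T(z) = \mR\}$ is then a multiple of a trapped measure, or zero. In both cases $\int f\,d\nu = 0$.
\end{proof}

\begin{lemma} \label{lemma_boundary}
If $p \in \partial M$, then $\delta_p \in \cM_\lambda$.
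\end{lemma}
\begin{proof}
Fix $\tau$ so that $(\tau+i\lambda)^2$ is not an eigenvalue on $\hM$. In normal coordinates at $p$, put $v_q = (-\Delta_g - (\tau+i\lambda)^2)^{-1}\partial_1^m\delta_q$. For $q \notin M$ this is a smooth exact solution in $M$. As $q \to p$, we have $v_q \to v_p$ locally uniformly away from $p$. The leading term of $v_p$ at $p$ is a derivative of order $m$ of the Euclidean fundamental solution. It is nonzero, analytic and homogeneous of degree $2-2m$, so $v_p \notin L^2(M)$. By Fatou's lemma $\norm{v_q}_{L^2(M)} \to \infty$, and therefore $\abs{v_q}^2 dV/\norm{v_q}_{L^2(M)}^2 \to \delta_p$. Now let $\tau \to \infty$ and take a diagonal sequence.
\end{proof}

The next proof uses time averages of coherent states, a standard source of quasimodes (see for instance \cite{EN}).

\begin{lemma} \label{lemma_invariant}
If $f \in \cM_0^\perp$, then $\int f\,d\nu = 0$ for every invariant probability measure $\nu$ on $S\hM$.
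\end{lemma}
\begin{proof}
By Lemma \ref{lemma_boundary}, $f$ is continuous on $\hM$. Let $P = \sqrt{-\Delta_g}$ on $\hM$, and let $\eps > 0$. There is $T \geq 1$ such that $\abs{(fv,v)} \leq \eps\norm{v}^2$ whenever $\tau \geq T$ and the $P$-spectrum of $v$ lies in $[\tau - 1/T, \tau + 1/T]$. Otherwise, normalized counterexamples with $T \to \infty$ would give a measure in $\cM_0$ not annihilating $f$.

Take a Schwartz function $\chi$ with $\norm{\chi}_{L^2} = 1$ and $\supp \widehat{\chi} \subset [-1/T,1/T]$. If the spectrum of $\psi$ lies in $[T+1,\infty)$, the bound applies to each function
\[
\widehat{\chi}(P-\tau)\psi = \int e^{it\tau}\chi(t)e^{-itP}\psi\,dt, \qquad \tau \in \mR.
\]
Integrating in $\tau$ and using Plancherel's theorem gives
\[
\Big\lvert \int \abs{\chi(t)}^2 (f e^{-itP}\psi, e^{-itP}\psi)\,dt \Big\rvert \leq \eps\norm{\psi}^2.
\]
Apply this to normalized coherent states concentrating at $z \in S\hM$, whose components below frequency $T+1$ tend to zero. Egorov's theorem \cite{Zw} yields $\lvert \int \abs{\chi(t)}^2 f(\gamma_z(t))\,dt \rvert \leq \eps$. Integration in $z$ against $\nu$ gives $\lvert \int f\,d\nu \rvert \leq \eps$.
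\end{proof}

\begin{proof}[Proof of Theorem \ref{thm_criterion}]
The conditions are necessary by \cite[Theorem 1.4]{DKLS} and Lemmas \ref{lemma_boundary} and \ref{lemma_invariant}. Conversely, let $f|_{\partial M} = 0$ and $I_{2\lambda}f = 0$. By Lemma \ref{lemma_decomposition} it suffices to prove \eqref{segments}.

If $\lambda > 0$, the function $F(z) = \int_0^\infty e^{-2\lambda t}f(\gamma_z(t))\,dt$ is continuous on $S\hM$. By Lemma \ref{lemma_ae} it vanishes almost everywhere over $\hM \setminus M$, and hence everywhere over $\partial M$. If $Z(z) < \infty$, then $T(z) = (t_1,t_2)$ with $t_1$ finite. The integral in \eqref{segments} equals
\[
e^{-2\lambda t_1}F(\phi_{t_1}z) - e^{-2\lambda t_2}F(\phi_{t_2}z) = 0,
\]
where the second term is absent if $t_2 = \infty$.

If $\lambda = 0$, let $T(z) = (t_1,t_2)$ be bounded. By the proviso, $\gamma_z(t_*) \notin M$ for some $t_*$. For each $j \in \{1,2\}$ we can approximate $\gamma_z$ by geodesics as in Lemma \ref{lemma_ae} which are outside $M$ at the times $t_j$ and $t_*$. Hence $\int_{t_*}^{t_j} f(\gamma_z(t))\,dt = 0$, and subtraction gives \eqref{segments}.
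\end{proof}

\section{Generic metrics} \label{sec_generic}

We identify the unit sphere bundles of different metrics by rescaling. The set of pairs $(g,z)$ with $z \in \Gamma_g$ is open, and the length $L(z)$ of the geodesic is continuous on it. Fix a countable base of relatively compact open sets $O \subset \partial_+SM$, closed under finite unions. Each set $\cG_O = \{g \in \cG \,;\, \overline{O} \subset \Gamma_g\}$ is open.

For $g \in \cG_O$, $a \in \mC$ and $w \in C_c^\infty(O)$, define
\[
W(\phi_t z) = e^{-at}w(z), \qquad z \in O, \ 0 \leq t \leq L(z),
\]
and $W = 0$ elsewhere. Then $W \in C^\infty(SM)$ and $(X+a)W = 0$. Write $\pi_*W(x) = \int_{S_xM} W\,dv$. Santal\'o's formula gives
\begin{equation} \label{santalo}
\int_O (I_a f)\,w\,d\mu = \int_M f\,\pi_*W\,dV, \qquad f \in C(M),
\end{equation}
where $d\mu$ is the flux measure on $\partial_+SM$. Let $N(g,a,O)$ be the space of $f \in L^2(M)$ for which the right side vanishes for all $w$.

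\begin{definition}
A pair $(a,f) \in \mC \times L^2(M)$ is \emph{persistent} for $(g,O)$ if, for every sequence $g_j \to g$ in $\cG_O$, there are $a_j \to a$ and $f_j \in N(g_j,a_j,O)$ with $f_j \to f$ in $L^2(M)$.
\end{definition}

\begin{lemma} \label{lemma_fort}
For all $g$ outside a meagre subset of $\cG_O$, every pair $(a,f)$ with $f \in N(g,a,O)$ is persistent.
\end{lemma}
\begin{proof}
Fix a Hilbert norm on $L^2(M)$ and an integer $R$. Let $E$ be the product of the disc $\{\abs{a} \leq R\}$ and the closed unit ball of $L^2(M)$ with its weak topology. This is a compact metrizable space. Put
\[
K(g) = \{(a,f) \in E \,;\, f \in N(g,a,O)\}.
\]
For fixed $w$, the density $\pi_*W\,dV$ depends continuously on $(g,a)$ in the uniform norm. Hence $K$ has closed graph, and $g \mapsto \operatorname{dist}(p,K(g))$ is lower semicontinuous for each $p \in E$.

A real semicontinuous function is continuous outside a meagre set. Discard these sets for all $R$ and for $p$ in a countable dense subset of $E$. If $g$ is a remaining metric and $g_j \to g$, then each $(a,f) \in K(g)$ is a limit in $E$ of points $(a_j,f_j) \in K(g_j)$. When $\norm{f} = 1$, weak convergence together with $\norm{f_j} \leq 1$ implies convergence in norm. The general case follows by scaling.
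\end{proof}

Call $\gamma \in \Gamma$ \emph{regular} if no two of its points, endpoints included, are conjugate with the maximal multiplicity $m-1$. This is an open condition on the metric and the initial vector. For $m=2$ it means that $\gamma$ has no conjugate points.

\begin{lemma} \label{lemma_regular}
If $m \geq 3$, regular geodesics are dense in $\Gamma_g$ for a generic $g$.
\end{lemma}
\begin{proof}
It suffices to make a given $\gamma \in \Gamma_g$ regular by an arbitrarily small conformal change. Then, for each $O$, the metrics for which $O$ contains a regular geodesic are open and dense in $\cG_O$.

In a parallel normal frame, let $Y(t,s)$ solve the matrix Jacobi equation $Y''+RY = 0$ in $t$, with $Y(s,s) = 0$ and $Y'(s,s) = I$. Choose $\delta > 0$ so that, for $g$ and all small perturbations considered below,
\begin{equation} \label{short_jacobi}
\norm{(t-s)^{-1}Y(t,s) - I} \leq 1/4, \qquad 0 < t-s \leq \delta.
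\end{equation}
The geodesic has finitely many self-intersections. Choose nonzero functions $\chi_j \geq 0$ in $C_c^\infty((0,L))$, finitely many and with disjoint supports avoiding the self-intersection times, so that every interval of length $\delta$ in $[0,L]$ contains one of the supports.

For symmetric matrices $B = (B_j)$, put $h_B = \frac12\sum_j \chi_j(t)\,B_j y \cdot y$ in Fermi coordinates $(t,y)$, cut off to a thin tube. For the metric $e^{2h_B}g$ the curve $\gamma$ is still a unit speed geodesic with the same parallel frame, and $R$ is replaced by $R - \sum_j \chi_j B_j$. Let $Y_B$ be the new solution.

Suppose that $Y_0(t,s) = 0$ with $t-s \geq \delta$, and choose $j$ with $\supp\chi_j \subset [s,s+\delta]$. The derivative $\dot{Y}$ in the direction $B_j$ solves $\dot{Y}''+R\dot{Y} = \chi_jB_jY$. Integrating the derivative of the Wronskian gives
\[
-Y'(t,s)^T\,\dot{Y}(t,s) = \int \chi_j(r)\,Y(r,s)^T B_j\,Y(r,s)\,dr.
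\]
By \eqref{short_jacobi} the right side is nonzero if $B_j \neq 0$. So $B \mapsto Y_B(t,s)$ has rank at least $m(m-1)/2 \geq 3$ at $B=0$.

By compactness, the set of $(B,s,t)$ with $B$ small, $t-s \geq \delta$ and $Y_B(t,s) = 0$ lies in finitely many submanifolds of codimension three. Its projection to the $B$ variables has measure zero. Any small $B$ outside this projection makes $\gamma$ regular.
\end{proof}

\section{Microlocal construction} \label{sec_microlocal}

Fix $g \in \cG_O$, and let $\Omega = \{\phi_t z \,;\, z \in O,\ 0<t<L(z)\}$. For $\psi \in C(M)$ define
\[
u^\psi(\phi_t z) = \int_t^{L(z)} e^{-a(s-t)}\psi(\gamma_z(s))\,ds.
\]
Then $(-X+a)u^\psi = \psi$ in $\Omega$. The function $u^\psi$ equals $I_a\psi$ at $t=0$ and vanishes at $t = L(z)$. It is smooth if $\psi$ is. We write $\nabla^v$ and $\operatorname{div}^v$ for the gradient and divergence on the spheres $S_xM$.

Let $D \subset\subset \Mi$ be open. Let $\Phi$ be smooth and real near $\overline{D}$, with $d\Phi \neq 0$ and positive definite Hessian. Let $\Sigma$ be the set of $\sigma = (x,v) \in \Omega$ with $x \in D$ and $d\Phi(v) = 0$ such that the following hold along the whole nontangential geodesic $\gamma_\sigma$ through $\sigma$, endpoints included:
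\begin{enumerate}
\item[(i)] the Jacobi field $J_\sigma$ with $J_\sigma(0) = 0$ and $J_\sigma'(0) = \nabla\Phi(x)$ vanishes only at $t=0$;
\item[(ii)] $d\Phi(\dot{\gamma}_\sigma(t)) \neq 0$ whenever $t \neq 0$ and $\gamma_\sigma(t) \in \overline{D}$.
\end{enumerate}
Both conditions hold automatically for small $t \neq 0$, so they are open conditions. Thus $\Sigma$ is a hypersurface transversal to $X$, and by (ii) each orbit in $\Omega$ meets it at most once. The fibre $\Sigma_x$ is an open subset of the unit sphere of $\nabla\Phi(x)^\perp$. It carries the usual measure, which is counting measure if $m=2$.

\begin{prop} \label{prop_key}
Let $(a,f)$ be persistent for $(g,O)$. Let $\beta \in C_c^\infty(\Sigma)$ satisfy $\int_{\Sigma_x}\beta\,dv = 0$ for all $x$, and put
\[
\ell(\psi) = \int_D\int_{\Sigma_x} \beta\,\br{\nabla\Phi,\nabla^v u^\psi}\,dv\,dV, \qquad \psi \in C^\infty(M).
\]
Then $\abs{\ell(\psi)} \leq C\norm{\psi-f}_{L^2(M)}$. If $\Phi$ and $\beta$ depend smoothly on a parameter, then $C$ is locally uniform in it.
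\end{prop}

On the flowout of $\Sigma$ define the phase $\varphi(\phi_t\sigma) = \Phi(\pi\sigma)$, so that $X\varphi = 0$. We claim that
\begin{equation} \label{vertical_phase}
\nabla^v\varphi(\phi_t\sigma) = -J_\sigma(t).
\end{equation}
Indeed, varying the direction at $\gamma_\sigma(t)$ by $e \perp \dot{\gamma}_\sigma(t)$ produces a Jacobi field $Y$ with $Y(t) = 0$ and $Y'(t) = e$. Since $d\Phi(\dot{\gamma}_\sigma(0)) = 0$, the variation of $\varphi$ is $\br{\nabla\Phi,Y(0)}$. The Wronskian of $J_\sigma$ and $Y$ is constant, so this equals $-\br{J_\sigma(t),e}$. By (i), it follows that $\nabla^v\varphi \neq 0$ off $\Sigma$.

The Morse lemma along the orbits gives a smooth function $\rho$ near $\Sigma$ with
\begin{equation} \label{morse}
\varphi = \Phi - \rho^2/2, \qquad \rho|_\Sigma = 0, \qquad \kappa := X\rho|_\Sigma > 0.
\end{equation}
From $d\Phi(v) = \rho X\rho$ we get $\nabla^v\rho = \kappa^{-1}\nabla\Phi$ on $\Sigma$. So $\rho$ can be used as a coordinate both along the orbits and on the spheres $S_xM$.

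For $b \in C_c^\infty(\Sigma)$ and $\eps > 0$, let
\begin{equation} \label{def_W}
W(\phi_t\sigma) = e^{-at}\,b(\sigma)\,e^{i\varphi/\eps},
\end{equation}
and $W=0$ elsewhere. This is one of the functions appearing in \eqref{santalo}. Put $b_0 = \abs{\nabla\Phi}\beta/\kappa$.

\begin{lemma} \label{lemma_null}
There are $b_1,b_2,\ldots \in C^\infty(\Sigma)$, supported in one compact set and depending smoothly on $a$, such that the choice $b = \sum_{j=0}^K \eps^jb_j$ gives
\[
\norm{\pi_*W}_{L^\infty(M)} = O(\eps^K)
\]
for every $K$, uniformly for $a$ in bounded sets.
\end{lemma}
\begin{proof}
By \eqref{vertical_phase}, the part of the fibre integral away from $\Sigma$ is $O(\eps^\infty)$. Near $\Sigma$ we use \eqref{morse} and stationary phase in $\rho$. For fixed $b$ this gives a uniform expansion
\[
\pi_*W \sim \sqrt{2\pi\eps}\,e^{-i\pi/4}e^{i\Phi/\eps}\sum_{k \geq 0}\eps^kL_kb, \qquad L_0b(x) = \frac{1}{\abs{\nabla\Phi}}\int_{\Sigma_x}\kappa b\,dv.
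\]
Each $L_kb$ is smooth, is supported in $\pi(\supp b)$, and depends smoothly on $a$. By hypothesis $L_0b_0 = 0$. Choose $\theta \in C_c^\infty(\Sigma)$ with $L_0\theta = 1$ on $\pi(\supp b_0)$, and set $b_j = -\theta\sum_{k=1}^j L_kb_{j-k}$. The first $K+1$ terms of the expansion then cancel.
\end{proof}

We next change the metric to $e^{2h}g$, where $h \in C_c^\infty(\Mi)$ is real and small in $C^2$. When parametrized by $g$-arclength, the new geodesics have acceleration $\nabla^\perp h = \nabla h - \br{\nabla h,v}v$. Let $W^h$ have the same incoming boundary values as $W$ and solve
\begin{equation} \label{perturbed_transport}
XW^h + \operatorname{div}^v(W^h\nabla^\perp h) + ae^hW^h = 0
\end{equation}
along the new orbits from $O$, with $W^h = 0$ elsewhere. The operator in \eqref{perturbed_transport} is the transpose of $-X - \br{\nabla h,\nabla^v\,\cdot\,} + ae^h$, and the latter maps the function $u^\psi$ of the new metric to $e^h\psi$. Integration by parts shows that the density in \eqref{santalo} for the new metric is $e^h\pi_*W^h\,dV_g$. Therefore
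\begin{equation} \label{orthogonality}
\int_M \tilde{f}\,e^h\,\pi_*W^h\,dV_g = 0 \qquad \text{for all } \tilde{f} \in N(e^{2h}g,a,O).
\end{equation}

Fix a real $\chi \in C_c^\infty(D)$ equal to one on $\pi(\supp b_0)$, and from now on let
\[
h = \chi\cos(\Phi/\eps), \qquad Z_hF = \operatorname{div}^v(F\nabla^\perp h) + ahF.
\]
Let $\dot{W}$ solve $(X+a)\dot{W} = -Z_hW$ with zero incoming values. For $\delta \leq \eps^4$ and $\eps$ small we have
\begin{equation} \label{taylor}
\norm{W^{\delta h} - W - \delta\dot{W}}_{L^\infty} = O(\delta^2\eps^{-4}),
\end{equation}
uniformly when $a$ is bounded and $b$ is bounded in $C^\infty$ with fixed compact support. To see this, note that $\norm{\dot{W}}_{C^1} = O(\eps^{-3})$. The difference in \eqref{taylor} has zero incoming values, and it solves \eqref{perturbed_transport}, with $\delta h$ in place of $h$, up to the error
\[
-\delta^2Z_h\dot{W} - a(e^{\delta h}-1-\delta h)(W+\delta\dot{W}) = O(\delta^2\eps^{-4}).
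\]
Since $\delta h \to 0$ in $C^2$, the zeroth order coefficient is bounded, and all the supports are covered by perturbed orbits from $O$ of bounded length. Integration along these orbits gives \eqref{taylor}.

\begin{lemma} \label{lemma_resonance}
Let $\eps \to 0$ along a sequence. Suppose that the amplitudes $b$ in \eqref{def_W} have a common compact support and tend to $b_0$ in $C^\infty$, and that the attenuations tend to $a$. Then $\eps^{1/2}\pi_*\dot{W}$ is bounded in $L^\infty(M)$, and for $\psi \in C^\infty(M)$
\[
\eps^{1/2}\int_M \psi\,\pi_*\dot{W}\,dV \to c_0\,\ell(\psi), \qquad c_0 = -\tfrac{i}{2}\sqrt{2\pi}\,e^{-i\pi/4}.
\]
\end{lemma}
\begin{proof}
Write $W = Be^{i\varphi/\eps}$. Then $Z_hW = \sum_\pm S_\pm e^{i(\varphi\pm\Phi)/\eps}$, where
\[
S_\pm = \mp\tfrac12\,\eps^{-2}\chi B\,\br{\nabla\Phi,\nabla^v\varphi} + \eps^{-1}s_\pm
\]
and $s_\pm$ is bounded in $C^\infty$ and supported over $\supp\chi$. We treat each sign separately, and split $S_\pm$ with a cutoff in $t$ into a part near $\Sigma$ and a part away from it. Below, $p_0,\ldots,p_4$ are functions bounded in $C^\infty$.

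On the part away from $\Sigma$, we have $X(\varphi\pm\Phi) = \pm d\Phi(v) \neq 0$ by (ii). Two integrations by parts along the orbits show that its contribution to $\dot{W}$ is $\eps^{-1}p_0e^{i(\varphi\pm\Phi)/\eps} + O(1)$, with $p_0$ supported away from $\Sigma$. By \eqref{vertical_phase} and one integration by parts in $v$, its contribution to $\pi_*\dot{W}$ is $O(1)$.

Near $\Sigma$ we have $\nabla^v\varphi = -\rho\nabla^v\rho$, and
\begin{equation} \label{two_phases}
\varphi\pm\Phi = (1\pm1)\varphi \pm \rho^2/2 = (1\pm1)\Phi - \rho^2/2.
\end{equation}
The contribution of this part to $\dot{W}(\phi_t\sigma)$ thus has the form
\[
e^{-at}e^{i(1\pm1)\varphi/\eps}\int_{-\infty}^{\rho}\big(\eps^{-2}r\,p_1(\sigma,r) + \eps^{-1}p_2(\sigma,r)\big)e^{\pm ir^2/2\eps}\,dr.
\]
Here $p_1,p_2$ have small compact support in $r$, and the upper limit is read as $-\infty$ before, and $+\infty$ after, the orbit crosses that support. Integrating the first term by parts gives
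\[
\eps^{-1}p_3\,e^{i(\varphi\pm\Phi)/\eps} + \eps^{-1}e^{-at}e^{i(1\pm1)\varphi/\eps}\int_{-\infty}^\rho p_4(\sigma,r)\,e^{\pm ir^2/2\eps}\,dr,
\]
with $p_3$ supported near $\Sigma$. The second term is uniformly $O(\eps^{-1/2})$ by van der Corput's lemma. The fibre integral of the first is $O(\eps^{-1/2})$ by the last expression in \eqref{two_phases}. This proves the bound.

To find the limit, we integrate by parts on $SM$:
\[
\int_M\psi\,\pi_*\dot{W}\,dV = -\int_{SM}u^\psi Z_hW = \int_{SM}W\big(\br{\nabla h,\nabla^vu^\psi} - ahu^\psi\big).
\]
After multiplication by $\eps^{1/2}$, this equals
\[
\sum_\pm \pm\frac{i}{2}\,\eps^{-1/2}\int_{SM}\chi B\,\br{\nabla\Phi,\nabla^vu^\psi}\,e^{i(\varphi\pm\Phi)/\eps} + O(\eps^{1/2}).
\]
Neither phase is stationary off $\Sigma$, by \eqref{vertical_phase}. On $\Sigma$ we have $d(\varphi+\Phi) = 2\,d\Phi \neq 0$, so the term with the plus sign tends to zero. The other phase is $-\rho^2/2$ near $\Sigma$. Stationary phase in $\rho$ gives the limit $c_0\ell(\psi)$, because $\chi\kappa b_0/\abs{\nabla\Phi} = \beta$.
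\end{proof}

\begin{proof}[Proof of Proposition \ref{prop_key}]
For each integer $K \geq 4$, use the amplitude $b$ of Lemma \ref{lemma_null} and put $\delta = \eps^K$. By that lemma and \eqref{taylor}, we can choose $\eps = \eps_K \leq 1/K$ so small that, for all attenuations of modulus at most $\abs{a}+1$,
\[
\norm{b-b_0}_{C^K} \leq 1/K, \qquad \norm{\eps^{1/2}\delta^{-1}\pi_*W^{\delta h} - \eps^{1/2}\pi_*\dot{W}}_{L^\infty} \leq 1/K.
\]
The metrics $g_K = e^{2\delta h}g$ do not depend on the attenuation. They converge to $g$ in $C^\infty$, since $\norm{\delta h}_{C^k} \leq C_k\eps_K^{K-k}$. Persistence gives $a_K \to a$ and $f_K \in N(g_K,a_K,O)$ with $f_K \to f$ in $L^2(M)$.

Let $G_K = \eps^{1/2}\delta^{-1}e^{\delta h}\pi_*W^{\delta h}$, constructed with the attenuation $a_K$. By Lemma \ref{lemma_resonance}, $G_K$ is bounded and $\int\psi G_K\,dV \to c_0\ell(\psi)$. By \eqref{orthogonality}, $\int f_KG_K\,dV = 0$. Hence
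\[
\abs{c_0\ell(\psi)} = \lim_{K\to\infty}\Big\lvert\int_M(\psi-f_K)\,G_K\,dV\Big\rvert \leq C\norm{\psi-f}_{L^2(M)}.
\]
The constant comes from the bound in Lemma \ref{lemma_resonance}. It involves only finitely many derivatives of $b_0$, $\chi$ and $\Phi$, and lower bounds for nonvanishing continuous functions on compact sets. So it is locally uniform in a parameter.
\end{proof}

\section{Injectivity of the ray transform} \label{sec_injectivity}

Let $f \in C(M)$ satisfy $I_af = 0$ on $O$. Write $u = u^f$ and $\check{u}(x,v) = u(x,-v)$. These functions are continuous, and their derivatives are taken in the sense of distributions.

\begin{lemma} \label{lemma_vertical}
Suppose that $(a,f)$ is persistent for $(g,O)$ and that all geodesics in $O$ are regular.
\begin{enumerate}
\item[(a)] If $m \geq 3$, the trace free part of $\nabla^v\nabla^vu$ vanishes in $\Omega$.
\item[(b)] If $m = 2$, then $\nabla^v(u+\check{u}) = 0$ on the set where $(x,v)$ and $(x,-v)$ both lie in $\Omega$.
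\end{enumerate}
\end{lemma}
\begin{proof}
Fix $(x_0,v_0)$ in the set in question, and let $\gamma$ be its geodesic, with $\gamma(0) = x_0$. Consider the vectors $\eta \perp v_0$ for which the Jacobi field with $J(0) = 0$ and $J'(0) = \eta$ has a second zero. By regularity they form a finite union of proper subspaces. The geodesic returns to $x_0$ at most finitely often, and never with velocity $\pm v_0$, since it is neither closed nor able to retrace itself. So there is $\eta_0 \perp v_0$, $\eta_0 \neq 0$, outside these subspaces and not orthogonal to any return velocity.

In normal coordinates at $x_0$, put $\Phi_\xi(x) = \xi\cdot x + \abs{x}^2$. If $D$ is a small ball about $x_0$, then (i) and (ii) hold for $\Phi_{\eta_0}$ at $(x_0,v_0)$. They therefore hold in a neighbourhood $Q$ of $(x_0,v_0,\eta_0)$ in the manifold $\{(x,v,\xi) \,;\, d\Phi_\xi(v) = 0\}$. In case (b) we add to $Q$ its image under $v \mapsto -v$.

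The projection $Q \to SM$ is a submersion, so $U = \br{\nabla\Phi_\xi,\nabla^vu}$ is a distribution on $Q$. Let $\beta \in C_c^\infty(Q)$ have zero integral in $v$ for each $(x,\xi)$. Apply Proposition \ref{prop_key} for each $\xi$, integrate in $\xi$, and let $\psi \to f$ uniformly. Since $u^\psi \to u$ uniformly, $U$ annihilates $\beta$. Thus $U$ does not depend on $v$ when $x$ and $\xi$ are fixed.

If $m=2$, this says that $\br{\eta,\nabla^vu(x,v)} = \br{\eta,\nabla^vu(x,-v)}$ for $\eta = \nabla\Phi_\xi(x)$. The right side equals $-\br{\eta,\nabla^v\check{u}(x,v)}$, which proves (b).

If $m \geq 3$, rotate $v$ towards a vector $e$ orthogonal to $v$ and $\eta$. The vector $\eta$ is parallel along this great circle, so $\nabla^v\nabla^vu(e,\eta) = 0$. As $\xi$ varies, $\eta$ fills an open subset of $v^\perp$. Write $\nabla^v\nabla^vu$ in a local orthonormal frame and pair it with a test function of $(x,v)$ supported near $(x_0,v_0)$. The resulting matrix has an open set of real eigenvectors, so it is a multiple of the identity. This proves (a).
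\end{proof}

\begin{proof}[Proof of Theorems \ref{thm_generic} and \ref{thm_surface}]
Discard the meagre sets of Lemma \ref{lemma_fort} for all $O$ in the base, and that of Lemma \ref{lemma_regular} if $m \geq 3$. Let $g$ be a remaining metric, and let $I_af = 0$ on $\cO$. By continuity it is enough to show that $f$ vanishes on each regular $\gamma \in \cO$. Choose a basic set $O \subset\subset \cO$ of regular geodesics which contains $\gamma$, and also contains its reverse if $m=2$. Then $(a,f)$ is persistent for $(g,O)$.

We first show that near each interior point of the orbit of $\gamma$,
\begin{equation} \label{affine}
u(x,v) = u_0(x) + \br{A(x),v}.
\end{equation}
Let $m \geq 3$. Since $u$ is continuous, Lemma \ref{lemma_vertical}(a) holds on each sphere $S_xM$ separately. So $\nabla^v\nabla^vu = k\,\mathrm{Id}$ there, for some distribution $k$. Taking the divergence gives $(m-2)\nabla^v(k+u) = 0$. Thus $u_0 = k+u$ is locally constant in $v$, and so is the vector $A = \nabla^vu - kv$. This gives \eqref{affine}.

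Let $m=2$. By Lemma \ref{lemma_vertical}(b), $u+\check{u}$ is locally a function $p(x)$. Subtracting $(X+a)\check{u} = f$ from $(-X+a)u = f$ gives $a(u-\check{u}) = dp(v)$. Since $a \neq 0$, we again obtain \eqref{affine}.

Now prolong the orbits near that of $\gamma$ slightly outside $M$ at both ends, and set $u=0$ there. Because $I_af = 0$ on $O$, the extension is continuous and solves $(-X+a)u = f$, with $f$ extended by zero. Formula \eqref{affine} holds on both sides of $\partial M$, and hence across it by continuity. The local coefficients $u_0$ and $A$ are continuous and uniquely determined by $u$. The transport equation becomes
\[
-\br{\nabla_vA,v} + \br{aA-\nabla u_0,v} + au_0 = f
\]
for $v$ in an open set. Separating spherical harmonics of degrees two and one shows that $A$ is a conformal Killing field and that $\nabla u_0 = aA$.

Conformal Killing fields are smooth, and one that vanishes on an open subset of a connected domain vanishes identically (see \cite{DS}; for $m=2$ they are holomorphic). Since $A=0$ on the prolonged part, a finite chain of neighbourhoods gives $A=0$ along the whole orbit. Then $u_0$ is constant along the chain, hence zero. So $u=0$ near the orbit, and $f=0$ on $\gamma$.

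Finally let $m \geq 3$ and $\cO = \Gamma$. By Lemma \ref{lemma_ae}, $I_a$ is injective on $C(M)$ for every $a$. Theorem \ref{thm_criterion} then shows that every $\cM_\lambda$ is total.
\end{proof}

\section{Examples on the sphere} \label{sec_examples}

\begin{proof}[Proof of Theorem \ref{thm_examples}]
Consider first $\lambda=0$, on either manifold. Let $f = F(x_{m+1})$, where $F \in C_c^\infty((-c,c))$ is odd. By symmetry $f$ integrates to zero over every great circle and over every maximal geodesic segment of finite length in $\Mi$. The flow is periodic, so $f$ has mean zero for every trapped measure. Lemma \ref{lemma_decomposition} gives $f \in \cM_0^\perp$, so this space is infinite dimensional. From now on let $a = 2\lambda \neq 0$.

(a) We show that $I_a$ is injective. The band is a union of totally geodesic two-dimensional bands, so we may take $m=2$. The kernel is invariant under rotations about the $x_3$ axis and under $x_2 \mapsto -x_2$. It is therefore enough to consider $f = (x_1+ix_2)^kF(x_3)$, with $k \geq 0$ and $F$ continuous.

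Use the geodesics $(\cos s, p\sin s, q\sin s)$, where $q = \sqrt{1-p^2} > c$. Substituting $z = q\sin s$ in $I_af = 0$ gives
\[
\int_{-c}^c E(z/q)\big(\sqrt{q^2-z^2}+ipz\big)^kF(z)\,dz = 0, \qquad E(y) = \frac{e^{-a\arcsin y}}{\sqrt{1-y^2}}.
\]
The integral is holomorphic in $p$ near the imaginary axis, and it vanishes for small real $p$. So it also vanishes at $p = -i\sqrt{q^2-1}$ for $q>1$. With $y = 1/q$ this reads
\begin{equation} \label{band}
\int_{-c}^c E(yz)\big(\sqrt{1-y^2z^2}+z\sqrt{1-y^2}\big)^kF(z)\,dz = 0, \qquad 0<y<1.
\end{equation}
Since $1+z$ divides $z^{2j}+z$ for $j \geq 1$, we have
\[
\sqrt{1-y^2z^2}+z\sqrt{1-y^2} = (1+z)\Big(1+\sum_{j\geq1}y^{2j}P_j(z)\Big),
\]
where $P_j$ is a polynomial of degree $2j-1$.

Write $e^{-a\arcsin y} = \sum_j e_jy^j$. This function solves $(1-y^2)w''-yw' = a^2w$, so
\[
e_0 = 1, \qquad e_1 = -a, \qquad (j+1)(j+2)e_{j+2} = (j^2+a^2)e_j.
\]
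As $a$ is real and nonzero, no Taylor coefficient $E_j = -(j+1)e_{j+1}/a$ of $E$ vanishes. The coefficient of $y^j$ in \eqref{band} is the integral of $(1+z)^kF(z)$ against a polynomial with leading term $E_jz^j$. Hence all moments of $(1+z)^kF$ vanish, and $F=0$. By Theorem \ref{thm_criterion}, $\cM_\lambda$ is total.

(b) On a nontangential geodesic parametrized from its midpoint we have $x_{m+1} = r\cos s$, with $c<r\leq1$. For $f = F(x_{m+1})$, the condition $I_af = 0$ becomes
\begin{equation} \label{abel}
\int_{-c}^r\frac{H(r,z)}{\sqrt{r-z}}\,F(z)\,dz = 0, \qquad H(r,z) = \frac{\cosh(a\arccos(z/r))}{\sqrt{r+z}}.
\end{equation}
The kernel $H$ is smooth for $r \geq c$ and $-c<z\leq r$, and $H(r,r) \neq 0$.

Take $F_0 \in C_c^\infty((-c,c))$. Its contribution $G(r)$ to \eqref{abel} is smooth on $[c,1]$. Impose the single linear condition $G(c) = 0$, and consider
\[
\int_c^r\frac{H(r,z)}{\sqrt{r-z}}\,F_1(z)\,dz = -G(r), \qquad c\leq r\leq1.
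\]
Abel inversion turns this into an equivalent Volterra equation of the second kind with continuous kernel. Its right side is a continuous multiple of $\int_c^rG'(z)(r-z)^{-1/2}\,dz$. So there is a solution $F_1 \in C([c,1])$ with $F_1(c) = 0$.

Let $F = F_0$ on $[-c,c]$ and $F = F_1$ on $[c,1]$. Then $f$ is continuous, vanishes near $\partial M$, and satisfies $I_af = 0$. Theorem \ref{thm_criterion}(a) gives $f \in \cM_\lambda^\perp$. The admissible $F_0$ form an infinite dimensional space, which completes the proof.
\end{proof}

\begin{thebibliography}{CFKU}

\bibitem[CFKU]{CFKU} C.~I.~C\^arstea, A.~Feizmohammadi, K.~Krupchyk, G.~Uhlmann, \emph{The anisotropic Calder\'on problem and its linearizations from local boundary measurements}, arXiv:2612.32591.

\bibitem[CL]{CL} M.~Ceki\'c, T.~Lefeuvre, \emph{Generic injectivity of the X-ray transform}, arXiv:2107.05119.

\bibitem[DS]{DS} N.~S.~Dairbekov, V.~A.~Sharafutdinov, \emph{On conformal Killing symmetric tensor fields on Riemannian manifolds}, Siberian Adv. Math. \textbf{21} (2011), 1--41.

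\bibitem[DKSU]{DKSU} D.~Dos Santos Ferreira, C.~E.~Kenig, M.~Salo, G.~Uhlmann, \emph{Limiting Carleman weights and anisotropic inverse problems}, Invent. Math. \textbf{178} (2009), 119--171.

\bibitem[DKLS]{DKLS} D.~Dos Santos Ferreira, Y.~Kurylev, M.~Lassas, M.~Salo, \emph{The Calder\'on problem in transversally anisotropic geometries}, J. Eur. Math. Soc. \textbf{18} (2016), 2579--2626. Numbering follows the arXiv version.

\bibitem[EN]{EN} S.~Eswarathasan, S.~Nonnenmacher, \emph{Strong scarring of logarithmic quasimodes}, arXiv:1507.08371.

\bibitem[Fo]{Fo} M.~K.~Fort, \emph{Points of continuity of semi-continuous functions}, Publ. Math. Debrecen \textbf{2} (1951), 100--102.

\bibitem[FSU]{FSU} B.~Frigyik, P.~Stefanov, G.~Uhlmann, \emph{The X-ray transform for a generic family of curves and weights}, J. Geom. Anal. \textbf{18} (2008), 89--108.

\bibitem[Gu]{Gu} C.~Guillarmou, \emph{Lens rigidity for manifolds with hyperbolic trapped sets}, J. Amer. Math. Soc. \textbf{30} (2017), 561--599.

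\bibitem[Jo]{Jo} F.~John, \emph{The ultrahyperbolic differential equation with four independent variables}, Duke Math. J. \textbf{4} (1938), 300--322.

\bibitem[MSU]{MSU} F.~Monard, P.~Stefanov, G.~Uhlmann, \emph{The geodesic ray transform on Riemannian surfaces with conjugate points}, Comm. Math. Phys. \textbf{337} (2015), 1491--1513.

\bibitem[OAI]{OAI} OpenAI, \emph{Smooth anisotropic uniqueness in the Calder\'on problem from one boundary patch}, preprint, September 2026, github.com/openai/math.

\bibitem[Sh]{Sh} V.~A.~Sharafutdinov, \emph{Integral geometry of tensor fields}, VSP, Utrecht, 1994.

\bibitem[SU]{SU} P.~Stefanov, G.~Uhlmann, \emph{Integral geometry of tensor fields on a class of non-simple Riemannian manifolds}, Amer. J. Math. \textbf{130} (2008), 239--268.

\bibitem[UV]{UV} G.~Uhlmann, A.~Vasy, \emph{The inverse problem for the local geodesic ray transform}, Invent. Math. \textbf{205} (2016), 83--120.

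\bibitem[Zw]{Zw} M.~Zworski, \emph{Semiclassical analysis}, Graduate Studies in Mathematics 138, American Mathematical Society, 2012.

\end{thebibliography}

\end{document}
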